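\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Space Lower Bounds for Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The line space of a cutting planes refutation is the largest number of inequalities held in memory at one time. With exponential coefficients, five lines always suffice. We give explicit $6$-CNFs of size polynomial in $n$ which need line space $\Omega(n^{1/7}/\log(nW))$ when the coefficients are at most $W$, however long the refutation is. We also prove a superlinear lower bound on total space, with no restriction on the coefficients, for the complete tree contradiction.
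\end{abstract}

\section{Introduction}

Let $F$ be an unsatisfiable CNF. A \emph{cutting planes refutation} of $F$ is a sequence of sets of integer linear inequalities, called \emph{configurations}, which starts with the empty set and ends with a set containing $0\ge1$. In each step we write down a clause of $F$ as an inequality, erase an inequality, or infer a new one. We allow any inference that is valid for $0/1$ points, so our lower bounds also cover the usual rules of addition and rounding. The \emph{line space} is the largest number of inequalities in a configuration. The \emph{total space} is the largest number of bits in the non-zero coefficients of a configuration. The study of these measures was proposed by Alekhnovich, Ben-Sasson, Razborov and Wigderson \cite{ABRW}, and the basic result about them is an upper bound.

\begin{thm}[Galesi, Pudl\'ak and Thapen \cite{GPT}]\label{five}
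Every unsatisfiable CNF has a cutting planes refutation with line space at most five.
\end{thm}

In weaker systems the situation is quite different. There, expansion of the clause--variable graph forces large space. Bennett, Bonacina, Galesi, Huynh, Molloy and Wollan \cite{BBG} proved optimal bounds for random $3$-CNFs in resolution and polynomial calculus by covering expanding bipartite graphs with short paths, and Roberts \cite{Rob} determined the sharp neighbourhood condition for such tree matchings. The refutations in Theorem \ref{five} escape these arguments by using exponentially large coefficients. So does cutting planes need large space once the coefficients are small?

Little has been known about this. Let $\CT_n$, the \emph{complete tree contradiction}, consist of all $2^n$ clauses of width $n$ on $n$ variables. It is shown in \cite{GPT} that $\CT_n$ needs line space $\Omega(\log\log\log n)$ when the coefficients are bounded by a constant. Communication complexity gives trade-offs between space and length \cite{HN,GP,dR}. In particular, de Rezende, Meir, Nordstr\"om, Pitassi, Robere and Vinyals \cite{dR} separate polynomial from unrestricted coefficients when both resources are limited. These trade-offs say nothing about very long refutations. To our knowledge it has remained possible that every CNF can be refuted in constant line space with coefficients polynomial in the number of variables. We show that this is far from true.

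\begin{thm}\label{summary}
There is an explicit family of unsatisfiable $6$-CNFs $F_n$, of size polynomial in $n$, such that every cutting planes refutation of $F_n$ whose coefficients have absolute value at most $W\ge1$ has line space
\[
\Omega\left(\frac{n^{1/7}}{\log(nW)}\right).
\]
\end{thm}

Our proof uses very little about inequalities, and we state the result in its natural generality.

\begin{defn}
Let $F$ be a CNF in $N$ variables. A \emph{refutation chain} for $F$ is a sequence of sets $\{0,1\}^N=A_0,A_1,\dots,A_\tau=\emptyset$ such that, for each $t$, some clause of $F$ is false at every point of $A_t\setminus A_{t+1}$. A set $A\subset\{0,1\}^N$ has a \emph{$K$-bit sketch} if there are elements $g_1,\dots,g_N$ of an abelian group of order at most $2^K$ such that $\sum_v x_vg_v$ determines whether $x\in A$.
\end{defn}

The solution sets of the configurations in a refutation form a refutation chain. A linear form with coefficients at most $W$ is determined on $\{0,1\}^N$ by its residue modulo $NW+1$. Hence any Boolean function of $s$ such forms, and in particular any conjunction of $s$ such inequalities, has an $s\log(NW+1)$-bit sketch. (Logarithms are to base $2$.)

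Let $G=(U,V,E)$ be a bipartite graph with $V=[n]$ in which every $u\in U$ has degree $3$. We call $G$ an \emph{$(\alpha,\delta)$-expander} if $|\Gamma(S)|\ge\alpha|S|$ for all $S\subset U$ with $|S|\le\delta n$. A $3$-CNF $\varphi$ in $z_1,\dots,z_n$ is \emph{based on} $G$ if there are bits $h_u$ such that each clause of $\varphi$ follows from one of the equations
\begin{equation}\label{xor}
\sum_{v\in\Gamma(u)}z_v\equiv h_u \pmod 2\qquad(u\in U).
\end{equation}
We compose $\varphi$ with the index function, as in \cite{RM}. Put $Q=n^{20}$. For each $v\in[n]$ take variables $y_{v,l}$, $p_{v,l}$ ($l\in[Q]$) and $o_{v,0},\dots,o_{v,Q}$. The $6$-CNF $\varphi^*$ has the \emph{pointer clauses} $o_{v,0}$, $\neg o_{v,Q}$ and $\neg o_{v,l-1}\vee p_{v,l}\vee o_{v,l}$, together with
\[
\neg p_{v_1,l_1}\vee\neg p_{v_2,l_2}\vee\neg p_{v_3,l_3}\vee C(y_{v_1,l_1},y_{v_2,l_2},y_{v_3,l_3})
\]
for each clause $C(z_{v_1},z_{v_2},z_{v_3})$ of $\varphi$ and all $l_1,l_2,l_3\in[Q]$. The pointer clauses make some $p_{v,l}$ true for each $v$, so $\varphi^*$ is unsatisfiable whenever $\varphi$ is.

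\begin{thm}\label{main}
For all $\alpha>3/2$ and $\delta>0$ there is $c>0$ such that the following holds for large $n$. If $\varphi$ is an unsatisfiable $3$-CNF in $n$ variables based on an $(\alpha,\delta)$-expander, then every refutation chain for $\varphi^*$ contains a set with no $cn^{1/7}$-bit sketch.
\end{thm}

The Tseitin formula of a cubic graph with $n$ edges and edge expansion $\kappa$ is based on a $(\frac{3+\kappa}{2},\frac13)$-expander. Theorem \ref{summary} therefore follows from any explicit family of cubic expanders. Theorem \ref{main} also applies, with high probability, when $\varphi$ is a random $3$-CNF of large constant density (see \cite{BBG} for the expansion).

For the complete tree contradiction no composition is needed. The next theorem raises the bound of \cite{GPT} from $\log\log\log n$ to $n^{1/7}/\log(nW)$.

\begin{thm}\label{tree}
There is $c>0$ such that, for large $n$, every refutation chain for $\CT_n$ contains a set with no $cn^{1/7}$-bit sketch.
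\end{thm}

This has a consequence for arbitrary coefficients. We know of no earlier lower bound on total space in cutting planes that is superlinear in the number of variables.

\begin{thm}\label{total}
Every cutting planes refutation of $\CT_n$ has total space $\Omega(n^{8/7}/\log n)$.
\end{thm}

We do not expect the exponent $1/7$ to be sharp. However, the trade-off between lines and coefficients is correct up to a polynomial, and Theorem \ref{main} is false with $\varphi$ in place of $\varphi^*$.

\begin{prop}\label{upper}
\begin{itemize}
\item[(i)] For $1\le b\le N$, every unsatisfiable CNF in $N$ variables has a cutting planes refutation with coefficients at most $2^b$ and line space $O(N/b)$.
\item[(ii)] An unsatisfiable Tseitin formula on a connected cubic graph has a refutation chain in which every set has a $4$-bit sketch.
\end{itemize}
\end{prop}

Section \ref{prelim} contains the three lemmas on which the lower bounds rest. We prove Theorem \ref{tree} in Section \ref{sectree}, where the argument is simplest, and Theorem \ref{main} in Section \ref{secmain}. Section \ref{tight} proves Proposition \ref{upper}, and Section \ref{sectotal} deals with total space.

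\section{Preliminary results}\label{prelim}

We will find nested intervals of time and nested sets of assignments. During the $r$th interval the chain hardly changes on the $r$th set, and yet it removes the whole of the next set. A configuration in the innermost interval must record its state on all of these sets at once, and each of them costs a bit of its sketch. The use of nested intervals comes from the work of Galesi, Ko\l odziejczyk and Thapen \cite{GKT} on polynomial calculus.

Let $\Omega=\Omega_1\times\dots\times\Omega_m$ be finite. We call the indices $i\in[m]$ \emph{blocks}. A \emph{box} is a non-empty product $Z=\prod_iZ_i\subset\Omega$, and $\mu_Z$ is the uniform measure on it. A set $A\subset\Omega$ is \emph{$k$-additive} if there are maps $g_i$ from $\Omega_i$ to an abelian group of order less than $2^k$ such that $\sum_ig_i(x_i)$ determines whether $x\in A$. We fix one choice of maps for each such set.

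Our first lemma uses a standard entropy increment to show that a few blocks usually have little effect on an additive set.

\begin{lem}\label{smooth}
Let $Z$ be a box, let $E$ be $k$-additive with maps $g_i$, and let $0<\theta<1$. There is a set $R$ of at most $50k^4/\theta$ blocks, and for each $i\notin R$ a set of \emph{typical} elements of $Z_i$, with the following properties.
\begin{itemize}
\item[(i)] Whether $u\in Z_i$ is typical depends only on $g_i(u)$, and at most a fraction $\theta/k$ of $Z_i$ is atypical.
\item[(ii)] If $T$ is a set of at most $k$ blocks outside $R$ and $u_i$ is typical for each $i\in T$, then $|\mu_Z(E\mid x_T=u_T)-\mu_Z(E)|\le1/10$.
\end{itemize}
\end{lem}

\begin{proof}
Let $x$ be uniform in $Z$, and write $\xi_i=g_i(x_i)$ and $\xi_R=\sum_{i\in R}\xi_i$. Put $\rho=\theta/(50k^3)$ and measure entropy in nats. Starting from $R=\emptyset$, add a block to $R$ as long as this raises $H(\xi_R)$ by more than $\rho$. Since $H(\xi_R)\le k$, we stop with $|R|\le k/\rho$. For $i\notin R$ we then have
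\[
I(\xi_i;\xi_R+\xi_i)=H(\xi_R+\xi_i)-H(\xi_R)\le\rho.
\]
Let $D_i(u)$ be the total variation distance between $\xi_R+g_i(u)$ and $\xi_R+\xi_i$. Pinsker's inequality gives $\E D_i(x_i)^2\le\rho/2$. Call $u$ typical if $D_i(u)\le1/(10k)$, so that (i) follows from Markov's inequality.

For (ii), replace $\xi_i$ by $g_i(u_i)$ in the full sum, for one $i\in T$ at a time. The other summands outside $R$ are independent of $(\xi_R,\xi_i)$, so each replacement moves the law of the sum by at most $D_i(u_i)$.
\end{proof}

The next lemma finds an interval in which the chain moves only a little. The chain may grow abruptly when something is erased, so we start at the last time that it is large. From then on, every gain has to be paid for by a loss. We allow signed measures for the sake of Section \ref{secmain}.

\begin{lem}\label{slow}
Let $\psi$ be a signed measure on a box $Z$, and let $0\le2\eta\le\gamma\le1/2$. Let $A_a,\dots,A_b$ be sets with $\psi(A_a)\ge1/2$ and $A_b\cap Z=\emptyset$. Suppose that
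\[
\psi(D\cap(A_t\setminus A_{t+1}))\le\eta\quad\text{and}\quad\psi(D\cap(A_{t+1}\setminus A_t))\ge-\eta
\]
for $a\le t<b$ and $D\in\{Z,A_a,\dots,A_b\}$. Then there are $a\le a'<b'\le b$ such that $E=A_{a'}$ satisfies
\[
\tfrac12\le\psi(E)\le\tfrac12+\gamma,\qquad\psi(E\setminus A_{b'})\ge\gamma,\qquad\psi(E\sd A_t)\le4\gamma\quad(a'\le t\le b').
\]
\end{lem}

\begin{proof}
Let $a'$ be the last time with $\psi(A_{a'})\ge1/2$. One step lowers $\psi(A_t)$ by at most $2\eta$, so $\psi(E)\le1/2+\gamma$. The function $\lambda(t)=\psi(E\setminus A_t)$ rises by at most $2\eta$ in one step, and $\lambda(a')=0$ while $\lambda(b)\ge1/2$. Let $b'$ be the first time after $a'$ with $\lambda(b')\ge\gamma$. For $a'\le t\le b'$ we have $\lambda(t)\le2\gamma$ and $\psi(A_t)\le\psi(E)$. Hence $\psi(A_t\setminus E)=\psi(A_t)-\psi(E)+\lambda(t)\le2\gamma$.
\end{proof}

\begin{defn}
A \emph{tower} consists of boxes $Z^1\supset\dots\supset Z^{k+1}$, with uniform measures $\mu_r$, and $k$-additive sets $E^1,\dots,E^k$, with maps $g^r_i$, such that for each $r\le k$:
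\begin{itemize}
\item[(T1)] every $g_i^r$ is constant on $Z_i^{r+1}$;
\item[(T2)] if $u\in Z^{r+1}$ and $T$ is a set of at most $k$ blocks, each with $|Z_i^{r+1}|>1$, then $1/4\le\mu_r(E^r\mid x_T=u_T)\le3/4$.
\end{itemize}
\end{defn}

The main lemma says that no $k$-additive set is close to every level of a tower.

\begin{lem}\label{tower}
Let a tower be given, and let $A$ be $k$-additive with maps $g_i$. Suppose that for each $r\le k$ and each $i$ we have disjoint non-empty subsets of $Z_i^r$, called \emph{$r$-tiles}, which cover all but a fraction $1/(16m^2)$ of $Z_i^r$, and on each of which $g_i$ and $g_i^r$ are constant.

Then there are $r\le k$, a set $T$ of at most $k$ blocks, and for each $i\in T$ a $q_i$-tile $C_i$ with $q_i\ge r$ and $|Z_i^{q_i}|>1$, with the following property. At least a fraction $1/(8m)$ of the points $w\in\prod_{i\notin T}Z_i^r$ have every coordinate in an $r$-tile and satisfy
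\[
\Big(\prod_{i\in T}C_i\Big)\times\{w\}\subset A\sd E^r.
\]
\end{lem}

\begin{proof}
For $r=k,k-1,\dots,1$ in turn, we choose a new block $i_r$ with $|Z^r_{i_r}|>1$, and two $r$-tiles $C_r^0,C_r^1$ in that block. Suppose that this has been done for all $q>r$. Fix $x_{i_q}\in Z^q_{i_q}$ for each $q>r$, and let $f$ be the indicator of $E^r$ as a function of the remaining blocks of $Z^r$. By (T1), $f$ does not depend on the values that we fixed.

By (T2), $f$ differs at two independent uniform points with probability at least $3/8$. Pass from one point to the other a block at a time. We find a block $i_r$ such that $f(u,w)\ne f(u',w)$ with probability at least $3/(8m)$, where $u,u'$ are uniform in $Z^r_{i_r}$, the point $w$ is uniform on the other remaining blocks, and all three are independent. In particular $|Z^r_{i_r}|>1$. The probability that $u$, $u'$ or some coordinate of $w$ lies in no $r$-tile is at most $(m+1)/(16m^2)\le1/(8m)$. So by averaging there are $r$-tiles $C_r^0,C_r^1$ such that at least a fraction $1/(4m)$ of the points $w$ have all coordinates in $r$-tiles and satisfy $f(C_r^0,w)\ne f(C_r^1,w)$. This completes the choice.

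The group of $A$ has fewer than $2^k$ elements, so there are distinct $\sigma,\sigma'\in\{0,1\}^k$ with
\[
\sum_qg_{i_q}(C_q^{\sigma_q})=\sum_qg_{i_q}(C_q^{\sigma'_q}).
\]
Let $r$ be the first place where they differ, and let $T=\{i_r,\dots,i_k\}$. The terms with $q<r$ cancel. Hence for every $w$, the indicator of $A$ takes one and the same value on the two boxes
\[
\Big(\prod_{q\ge r}C_q^{\sigma_q}\Big)\times\{w\}\quad\text{and}\quad\Big(\prod_{q\ge r}C_q^{\sigma'_q}\Big)\times\{w\}.
\]
For each of the points $w$ found at stage $r$, exactly one of these boxes lies in $E^r$ and the other is disjoint from $E^r$. So one of them lies in $A\sd E^r$. The same choice from $\sigma,\sigma'$ works for at least half of these points.
\end{proof}

Both lower bounds use the same parameters. Given a constant $0<\theta\le1/200$, put $c=\theta/10$ and
\[
k=\lfloor cn^{1/7}\rfloor+1,\qquad m=\lceil n^{5/7}\rceil,\qquad j=\lceil12\theta m/k\rceil,\qquad\gamma=2^{-\sqrt n}.
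\]
Partition $[n]$ into sets $V_1,\dots,V_m$, each of size at most $2n/m$. From now on $n$ is large. Since $j=\Theta(n^{4/7})$, for any $R$ given by Lemma \ref{smooth} we have
\begin{equation}\label{par}
|R|+j\le\frac{14\theta m}{k},\qquad mk^2\le\theta n,\qquad\binom mj\Big(\frac{2\theta}{k}\Big)^j\le2^{-j}\le\frac\gamma8.
\end{equation}

\section{Proof of Theorem \ref{tree}}\label{sectree}

Take $\theta=1/200$ and $\Omega_i=\{0,1\}^{V_i}$. Suppose that $A_0,\dots,A_\tau$ is a refutation chain for $\CT_n$ in which every set has a $cn^{1/7}$-bit sketch. Then every $A_t$ is $k$-additive, and $|A_t\setminus A_{t+1}|\le1$.

We construct a tower and nested intervals $[a_r,b_r]$ with $Z^r\subset A_{a_r}\setminus A_{b_r}$ and $|Z^r|\ge2^{n/2}$. Start with $Z^1=\Omega$ and $[a_1,b_1]=[0,\tau]$. Given $Z^r$, apply Lemma \ref{slow} with $\psi=\mu_r$ and $\eta=2^{-n/2}$. Call the resulting interval $[a_{r+1},b_{r+1}]$, and put $E^r=A_{a_{r+1}}$. Apply Lemma \ref{smooth} to $Z^r$ and $E^r$, obtaining $R$ and the typical elements.

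The set $P=Z^r\cap(E^r\setminus A_{b_{r+1}})$ has measure at least $\gamma$. By \eqref{par}, the points with at least $j$ atypical coordinates have measure at most $\gamma/2$. For every other point $x\in P$, let $Z(x)$ be the box of all $x'\in Z^r$ such that
\begin{itemize}
\item $x'_i=x_i$ if $i\in R$ or $x_i$ is atypical, and
\item in every other block, $x'_i$ and $x_i$ have the same image under the map of $E^r$ and under the map of $A_{b_{r+1}}$.
\end{itemize}
Then $x\in Z(x)\subset P$. There are at most $2^m\cdot2^{28\theta n/k}\cdot2^{2km}$ different boxes $Z(x)$, and we let $Z^{r+1}$ be the largest. Thus
\[
\log|Z^r|-\log|Z^{r+1}|\le\sqrt n+1+m+\frac{28\theta n}{k}+2km.
\]
Over $k$ stages these losses total at most $31\theta n<n/2$, as required. Condition (T1) is immediate. A block with $|Z_i^{r+1}|>1$ lies outside $R$, and all elements of $Z_i^{r+1}$ are typical. Since $\mu_r(E^r)$ is within $\gamma$ of $1/2$, condition (T2) follows from Lemma \ref{smooth}(ii).

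Now let $A=A_{a_{k+1}}$. The time $a_{k+1}$ lies in every interval, so $\mu_r(A\sd E^r)\le4\gamma$ for all $r\le k$. But Lemma \ref{tower}, with single points as tiles, gives an $r$ with
\[
\mu_r(A\sd E^r)\ge\frac{2^{-2kn/m}}{8m}=2^{-O(n^{3/7})}>4\gamma.
\]
This is a contradiction. \qed

\section{Proof of Theorem \ref{main}}\label{secmain}

A single clause of $\varphi^*$ removes far more than a fraction $\gamma$ of all assignments, so we cannot apply Lemma \ref{slow} to the uniform measure. We first construct a signed measure which gives almost no weight to the removed points and is almost non-negative on all the sets that we use. We then repeat the argument of Section \ref{sectree}.

The tools for the construction are known. The function $\Psi$ below is that of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}. Pushing such a function through a gadget goes back to \cite{CLRS,KMR}, and Lemmas \ref{index} and \ref{rect} adapt the dense rectangle method of \cite{GLMWZ,GPW}. We include proofs of the forms that we need.

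Put $d=\lfloor(2\alpha-3)\delta n/2\rfloor$, and choose $\theta\le1/200$ so that $29\theta n\le d/8$. Suppose that $A_0,\dots,A_\tau$ is a refutation chain for $\varphi^*$ in which every set has a $cn^{1/7}$-bit sketch.

Given \emph{pointers} $\pi\in[Q]^n$ and \emph{strings} $y\in(\{0,1\}^Q)^n$, set $p_{v,l}=1$ exactly when $l=\pi_v$, and $o_{v,l}=1$ exactly when $l<\pi_v$. This satisfies the pointer clauses. We restrict the chain to these assignments $x=(\pi,y)$, so that
\[
\Omega_i=[Q]^{V_i}\times(\{0,1\}^Q)^{V_i}.
\]
Each $A_t$ is $k$-additive, with maps of the form $g_i(\pi,y)=g_i'(\pi)+g_i''(y)$. Define $z(x)\in\{0,1\}^n$ by $z_v=y_{v,\pi_v}$. A \emph{rectangle} is the product of a set of pointer tuples and a set of string tuples.

\medskip\noindent\textbf{Legal assignments.}
For $B\subset[n]$ write $\chi_B(z)=(-1)^{\sum_{v\in B}z_v}$. For $S\subset U$, let $\partial S$ be the set of vertices with an odd number of neighbours in $S$, and let $h(S)=\sum_{u\in S}h_u$. If $|S|\le\delta n$, then counting vertices with just one neighbour in $S$ gives
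\[
|\partial S|\ge2|\Gamma(S)|-3|S|\ge(2\alpha-3)|S|.
\]
For $I\subset[n]$ with $|I|\le d$, let $\mathcal S_I$ consist of the sets $S$ with $|S|\le\delta n$ and $\partial S\subset I$. Its members have size at most $\delta n/2$. So $\mathcal S_I$ is a group under symmetric difference, and $\partial$ is injective on it. Define
\[
\Psi=\sum_{|S|\le\delta n,\ |\partial S|\le d}(-1)^{h(S)}\chi_{\partial S},\qquad\Psi_I=\sum_{S\in\mathcal S_I}(-1)^{h(S)}\chi_{\partial S}.
\]
The Fourier coefficients of $\Psi$ lie in $\{0,\pm1\}$, so $|\Psi|\le2^n$. Also, $\Psi_I$ is the average of $\Psi$ over the coordinates outside $I$.

Call $\zeta\in\{0,1\}^I$ \emph{legal} if $\chi_{\partial S}(\zeta)=(-1)^{h(S)}$ for all $S\in\mathcal S_I$. As $\Psi_I(\zeta)$ is a character sum over $\mathcal S_I$, it equals $|\mathcal S_I|$ if $\zeta$ is legal and $0$ otherwise. It follows that restrictions of legal assignments are legal. It also follows, by averaging, that a legal $\zeta$ has a legal extension to any $I'\supset I$ with $|I'|\le d$. Every legal extension $\zeta'$ satisfies $\Psi_{I'}(\zeta')\ge\Psi_I(\zeta)\ge1$. Finally, if $\Gamma(u)\subset I$, then a legal $\zeta$ satisfies the equation \eqref{xor} for $u$.

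The \emph{bias} of a random vector $z$ on a set $F\subset[n]$ is
\[
\Lambda=\sum_{\emptyset\ne B\subset F}2^{|B|}\,|\E\chi_B(z)|.
\]
By Fourier inversion,
\begin{equation}\label{range}
\Pr(z_B=\xi)\ge(1-\Lambda)2^{-|B|}\qquad\text{for all }B\subset F\text{ and }\xi\in\{0,1\}^B.
\end{equation}

\begin{lem}\label{mean}
Suppose that $|I|\le d/4$, that $z_I=\zeta$ with probability one, and that $z$ has bias $\Lambda$ on $[n]\setminus I$. Then $|\E\Psi(z)-\Psi_I(\zeta)|\le\Lambda(\Psi_I(\zeta)+2^{-d/2})$.
\end{lem}

\begin{proof}
Expand $\Psi(\zeta,\cdot)$ as $\sum_{B\cap I=\emptyset}e_B\chi_B$, so that $e_\emptyset=\Psi_I(\zeta)$. If $|B|\le d-|I|$, then $e_B$ is a Fourier coefficient of the non-negative function $\Psi_{I\cup B}(\zeta,\cdot)$, whose mean is $\Psi_I(\zeta)$. So $|e_B|\le\Psi_I(\zeta)$. Otherwise $|e_B|\le2^{|I|}\le2^{|B|-d/2}$.
\end{proof}

A set $X$ of pointer tuples is \emph{dense} on $F$ if, for each $B\subset F$, no value of $\pi_B$ occurs on more than a fraction $Q^{-|B|/2}$ of $X$. Given any non-empty $X$, take a maximal $I\subset F$ such that some value of $\pi_I$ occurs on at least a fraction $Q^{-|I|/2}$ of $X$, and keep only the tuples with this value. By maximality the result is dense on $F\setminus I$. We call this \emph{restoring density} on $F$. The \emph{size fraction} of a set of tuples is its size divided by the number of all tuples with the same indices.

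\begin{lem}\label{index}
Let $F\subset F'\subset[n]$. Let $X\subset[Q]^{F'}$ be dense on $F$, and let $Y\subset(\{0,1\}^Q)^{F'}$ have size fraction at least $2^{-n^2}$. Let $\Lambda(\pi,Y)$ be the bias on $F$ of $z(\pi,y)$ for uniform $y\in Y$. Then $\E_{\pi\in X}\Lambda(\pi,Y)\le8n^{-3}$.
\end{lem}

\begin{proof}
Let $f$ be the indicator of $Y$, scaled to have mean one. The hypercontractive inequality (see \cite[Chapter 9]{OD}) states that $\sum_D\rho^{|D|}\hat f(D)^2\le\|f\|_{1+\rho}^2$ for $0\le\rho\le1$. For $\rho=n^{-2}$ the right side is at most $4$, so $\sum_{|D|=l}\hat f(D)^2\le4n^{2l}$.

Fix $B\subset F$ with $|B|=l$. Then $\E_y\chi_B(z(\pi,y))=\hat f(D)$ for $D=\{(v,\pi_v):v\in B\}$, and each $D$ arises with probability at most $Q^{-l/2}$. By Cauchy--Schwarz, $\E_\pi|\hat f(D)|\le2n^lQ^{-l/4}=2n^{-4l}$. Summing over $B$ gives the bound $2\sum_{l\ge1}(2n^{-3})^l\le8n^{-3}$.
\end{proof}

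\medskip\noindent\textbf{Cells.}
For $1\le r\le k+1$, a \emph{cell of rank $r$} is a box $Z$ with $Z_i=X_i\times Y_i$, together with a set $J\subset[n]$ and a legal $\beta\in\{0,1\}^J$, such that $z_J=\beta$ throughout $Z$ and the following hold.
\begin{itemize}
\item[(C1)] At most $14\theta m(r-1)/k$ blocks are \emph{dead}. For these, $|Z_i|=1$ and $V_i\subset J$.
\item[(C2)] The other blocks are \emph{live}. For these, writing $J_i=J\cap V_i$, the pointers $\pi_{J_i}$ are constant on $X_i$, the set $X_i$ is dense on $V_i\setminus J$, and $X_i$ has size fraction at least $2^{-6k(r-1)}Q^{-|J_i|/2}$.
\item[(C3)] For each live block, $Y_i$ has size fraction at least $2^{-6k(r-1)-|J_i|}$.
\end{itemize}
In a live block $X_i$ has size fraction at most $Q^{-|J_i|}$, so $Q^{|J_i|/2}\le2^{6k^2}$ and $|J_i|\le k^2$. Thus (C1) and (C2) alone give
\begin{equation}\label{J}
|J|\le28\theta n+mk^2\le d/8.
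\end{equation}
Each live $Z_i$ has size fraction at least $2^{-20k^2}$, so their product has size fraction at least $2^{-n}$. The signed measure of the cell is
\[
\psi(D)=\frac{\E_{x\in Z}\big[1_D(x)\,\Psi(z(x))\big]}{\Psi_J(\beta)}.
\]
Put $\varepsilon=2^{1-d/2}$ and $\eta=2^{d/4}\varepsilon$.

\begin{lem}\label{rect}
Every rectangle $X\times Y$ inside a cell satisfies $\psi(X\times Y)\ge-\varepsilon$. If $\psi(X\times Y)>\varepsilon$ and $|I_0|\le d/2$, then $z_{J\cup I_0}$ is legal at some point of $X\times Y$.
\end{lem}

\begin{proof}
The dead blocks are constant, so we regard $X$ and $Y$ as indexed by the union $F'$ of the live sets $V_i$. While what remains of $X$ has size fraction at least $Q^{-d/16}$, restore density on $F'$ and remove the resulting piece. A piece which fixes the pointers in $I$ has size fraction between $Q^{-d/16-|I|/2}$ and $Q^{-|I|}$, so $|I|\le d/8$. For each piece, split $Y$ according to the value of $z_I$.

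Discard the final remainder of $X$, and discard the parts of $Y$ with size fraction below $2^{-n^2}$. The discarded points contribute at most
\[
2^n\cdot2^n\big(Q^{-d/16}+2^{n-n^2}\big)\le2^{-d/2}
\]
to $\psi(X\times Y)$ in absolute value.

On each surviving rectangle $z_{I\cup J}$ is constant, and $|I\cup J|\le d/4$. By Lemma \ref{index} and the triangle inequality, $z$ has bias at most $1/2$ on the other coordinates. By Lemma \ref{mean}, the mean of $\Psi$ on this rectangle is at least $-2^{-d/2}$, and it is at most $2^{-d/2}$ if $z_{I\cup J}$ is illegal. This proves the first statement.

If $\psi(X\times Y)>\varepsilon$, then $z_{I\cup J}$ is legal on some surviving rectangle. Extend it legally to $I\cup J\cup I_0$. By \eqref{range}, this extension occurs at a point of the rectangle.
\end{proof}

In particular, a disjoint union of at most $2^{d/4}$ rectangles in a cell has measure at least $-\eta$. Within a cell, any Boolean combination of three sets of the chain is a disjoint union of at most $2^{6k}$ rectangles: split according to $\sum_ig_i'(\pi)$ and $\sum_ig_i''(y)$ for each of the three. Moreover, for all $x\in A_t\setminus A_{t+1}$ the vector $z(x)$ falsifies one fixed clause of $\varphi$, and so violates one fixed equation $u$. Taking $I_0=\Gamma(u)$, we see that each rectangle of the cell inside $A_t\setminus A_{t+1}$ has measure at most $\varepsilon$. Hence \emph{the two displayed hypotheses of Lemma \ref{slow} hold in every cell}.

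\medskip\noindent\textbf{Tiles.}
Fix a cell and two sets $A_t,A_{t'}$. In a live block, split $X_i$ into at most $2^{2k}$ classes $X'$ according to the two maps $g_i'$. Split $Y_i$ into at most $2^{2k}$ classes $Y'$ according to the two maps $g_i''$. For $x_i=(\pi,y)\in Z_i$, let $\Lambda_i(x_i)=\Lambda(\pi,Y')$ be the bias on $V_i\setminus J$, where $Y'$ is the class of $y$. In a dead block put $\Lambda_i=0$.

Classes $Y'$ of size fraction below $2^{-n^2}$ make up at most a fraction $2^{2k+20k^2-n^2}$ of $Y_i$, and always $\Lambda_i\le3^n$. So Lemma \ref{index} gives
\begin{equation}\label{bias}
\E_{Z_i}\Lambda_i\le9n^{-3}.
\end{equation}
Split each $X'\times Y'$ into two rectangles, according to whether $\Lambda_i\le1/(4m)$. We call the resulting rectangles \emph{patches}; there are at most $2^{4k+1}$ in each block. A \emph{tile} is a patch on which $\Lambda_i\le1/(4m)$ and which occupies at least a fraction $2^{-5k}$ of $Z_i$. The point of a dead block is its only patch, and is a tile. By \eqref{bias}, the fraction of $Z_i$ in no tile is at most
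\begin{equation}\label{cover}
36mn^{-3}+2^{1-k}\le\frac1{16m^2}.
\end{equation}

Let $D$ be a union of products of patches. Then $D$ is a disjoint union of sets $\{\pi\}\times\prod_iY_i'$, with each $Y_i'$ a class. On such a set the blocks are independent, so the bias of $z$ outside $J$ is $\Lambda=\prod_i(1+\Lambda_i)-1$. Lemma \ref{mean} gives $|\psi(D)-\mu_Z(D)|\le2\E_Z[1_D\Lambda]$. Together with \eqref{bias}, this shows that
\begin{equation}\label{compare}
|\psi(D)-\mu_Z(D)|\le\frac1n\qquad\text{and}\qquad\psi(D)\le2\E_Z\Big[1_D\prod_i(1+\Lambda_i)\Big].
\end{equation}
These bounds apply in particular to $D=Z$ and to $D=Z\cap A_t$.

\medskip\noindent\textbf{The tower.}
We construct cells $(Z^r,J^r,\beta^r)$ of rank $r$, with measures $\psi_r$, and nested intervals $[a_r,b_r]$ such that $Z^r\subset A_{a_r}\setminus A_{b_r}$. Each $\beta^{r+1}$ will extend $\beta^r$. Start with $Z^1=\Omega$, $J^1=\emptyset$ and $[a_1,b_1]=[0,\tau]$.

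Given the $r$th cell, we have $\psi_r(A_{a_r})\ge1/2$ by \eqref{compare}. Apply Lemma \ref{slow} to obtain $[a_{r+1},b_{r+1}]$ and $E^r=A_{a_{r+1}}$. By \eqref{compare} again, $|\mu_r(E^r)-1/2|\le\gamma+1/n$. Apply Lemma \ref{smooth} to $Z^r$ and $E^r$, and form the patches and tiles for the pair $E^r,A_{b_{r+1}}$.

Call a block $i\notin R$ \emph{bad} for $x$ if $x_i$ is atypical or lies in no tile. This depends only on the patch containing $x_i$. By \eqref{bias} and \eqref{cover},
\[
\E\big[(1+\Lambda_i)1_{\{i\text{ is bad}\}}\big]\le\frac\theta k+\frac1{16m^2}+\frac9{n^3}\le\frac{2\theta}k.
\]
The set $P=Z^r\cap(E^r\setminus A_{b_{r+1}})$ is a union of products of patches, and $\psi_r(P)\ge\gamma$. By \eqref{compare} and \eqref{par}, the points of $P$ with at least $j$ bad blocks have $\psi_r$-measure at most
\[
2\binom mj\Big(\frac{2\theta}k\Big)^j(1+9n^{-3})^m\le\frac\gamma2.
\]
So some product of patches $\Pi\subset P$ has fewer than $j$ bad blocks and satisfies
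\[
\psi_r(\Pi)\ge\gamma\,2^{-1-(4k+1)m}>\varepsilon.
\]

Let $I_0$ be the union of the sets $V_i$ for which $i\in R$ or $i$ is bad for $\Pi$. By Lemma \ref{rect}, there is $x^*\in\Pi$ at which $z_{J^r\cup I_0}$ is legal. Declare these blocks dead, with $Z_i^{r+1}=\{x_i^*\}$, and leave the old dead blocks as they are. By \eqref{par}, (C1) holds with rank $r+1$.

In every other block, $\Pi_i$ is a tile $X''\times Y'$. Restore density to $X''$ on $V_i\setminus J^r$. Let $X_i^{r+1}$ be the result and let $I_i$ be the set of newly fixed pointers. Put $J^{r+1}=J^r\cup I_0\cup\bigcup_iI_i$. Then (C2) holds with rank $r+1$, so $|J^{r+1}|\le d/8$ by \eqref{J}. We may therefore extend $z(x^*)_{J^r\cup I_0}$ to a legal assignment $\beta^{r+1}$ on $J^{r+1}$.

Let $Y_i^{r+1}$ consist of the $y\in Y'$ which give $z_{I_i}=\beta^{r+1}_{I_i}$ with these fixed pointers. Since $\Lambda_i\le1/(4m)$ on the tile, \eqref{range} shows that $Y_i^{r+1}$ is at least a fraction $2^{-|I_i|-1}$ of $Y'$. Hence (C3) holds, and we have a cell $Z^{r+1}\subset\Pi\subset P$ of rank $r+1$.

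Condition (T1) holds because $Z^{r+1}$ lies in a product of patches. Every block that is still live lies outside $R$ and has only typical elements, so (T2) follows from Lemma \ref{smooth}(ii). We have built a tower.

\medskip\noindent\textbf{The contradiction.}
Let $A=A_{a_{k+1}}$, so that $\psi_r(A\sd E^r)\le4\gamma$ for every $r\le k$. As $r$-tiles, take the tiles of $Z^r$ for the pair $E^r,A$. By \eqref{cover}, Lemma \ref{tower} applies. It gives $r$, $T$ and $q_i$-tiles $C_i$. Let $H\subset A\sd E^r$ be the product of $\prod_{i\in T}C_i$ with the set of all points $w$ having the property in that lemma. The latter set is a union of products of $r$-tiles. Each $i\in T$ is live in $Z^{q_i}$, so $C_i$ has size fraction at least $2^{-20k^2-5k}$. Therefore
\[
\mu_r(H)\ge\frac{2^{-k(20k^2+5k)}}{8m}=2^{-O(n^{3/7})}.
\]

Put $I=J^r\cup\bigcup_{i\in T}(J^{q_i}\cap V_i)$. On $H$ the vector $z_I$ is a fixed restriction $\zeta$ of $\beta^k$, so it is legal and extends $\beta^r$. The set $H$ is a disjoint union of sets $\{\pi\}\times\prod_iY_i'$, where $Y_i'$ is the string side of the tile in block $i$. On each of these sets, the bias of $z$ outside $I$ is at most $(1+\frac1{4m})^m-1<\frac13$. By Lemma \ref{mean}, the mean of $\Psi$ on each is at least $\Psi_I(\zeta)/2\ge\Psi_{J^r}(\beta^r)/2$. Thus $\psi_r(H)\ge\mu_r(H)/2$.

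Finally, for $i\in T$, cut each patch of $Z^r_i$ into at most three rectangles so that $C_i$ becomes a union of pieces. This expresses the part of $Z^r\cap(A\sd E^r)$ outside $H$ as a disjoint union of at most $(3\cdot2^{4k+1})^m\le2^{d/4}$ rectangles. Hence
\[
\psi_r(A\sd E^r)\ge2^{-O(n^{3/7})}-\eta>4\gamma.
\]
This contradiction proves the theorem. \qed

\section{Optimality}\label{tight}

We now give the two upper bounds. The first is the lexicographic enumeration behind Theorem \ref{five}, spread over several inequalities.

\begin{proof}[Proof of Proposition \ref{upper}]
(i) Read $x\in\{0,1\}^N$ as a binary number, and cut it into $\lceil N/b\rceil$ digits $D_1(x),D_2(x),\dots$ of at most $b$ bits, with the most significant first. For a fixed $a\in\{0,1\}^N$, let $L_i(x)$ count the bits before the $i$th digit in which $x$ differs from $a$. This is an affine function of $x$. We have $x\ge a$ if and only if
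\[
D_i(x)+2^bL_i(x)\ge D_i(a)\quad\text{for all }i.
\]
These inequalities, together with a clause that is false at $a$, imply the inequalities for $a+1$. For the last value of $a$ they imply $0\ge1$. Running through all $a$ gives the refutation.

(ii) Order the vertices, and let $B_i$ be the solution set of the sum of the first $i$ parity equations. To pass from $B_i$ to $B_{i+1}$, intersect with the clauses of the next vertex one at a time, and then enlarge the result to $B_{i+1}$. Every set along the way is determined by one parity and three variables. The last set is empty, since the sum of all the equations is $0\equiv1$.
\end{proof}

\section{Total space}\label{sectotal}

We finish by removing the restriction on the coefficients. As in the total space bounds for resolution \cite{ABRW,Bon}, we look at the first line that excludes a large subcube. Every non-trivial line before it must involve many variables, and we show that such a line is expensive to store in comparison with its sketch.

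\begin{proof}[Proof of Theorem \ref{total}]
Consider a refutation of $\CT_n$ with total space $S$, and let $A_0,\dots,A_\tau$ be its chain. Write each inequality as $\sum_va_v\ell_v\ge b$, where each $\ell_v$ is $x_v$ or $1-x_v$ and each $a_v\ge0$. Put $h=\lceil n/2\rceil$. Call the inequality \emph{strong} if its $h$ smallest coefficients sum to less than $b$. A strong inequality is false on a whole subcube of dimension $h$, obtained by setting the other $\ell_v$ to $0$.

Suppose that an inequality is not strong. If $b\le0$, it always holds and we ignore it. Otherwise let $M$ be its $h$th smallest coefficient, so that $1\le b\le hM$. Let $\lambda\ge1$ be the number of bits of $M$. At least $n/2$ coefficients are at least $M$, so the inequality occupies at least $\lambda n/2$ bits. Replacing each $a_v$ by $\min(a_v,b)$ does not change its solution set. This set therefore has a sketch of $\log(n^2M+1)\le4\lambda\log n$ bits. Summing over inequalities, we see that a configuration with no strong inequality has a sketch of $8(S/n)\log n$ bits.

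The inequality $0\ge1$ is strong, so there is a first time $t$ at which a strong inequality appears. Let $Z$ be a subcube of dimension $h$ on which it is false. Then $A_0\cap Z,\dots,A_{t-1}\cap Z,\emptyset$ is a refutation chain for $\CT_h$, and each of its sets has a sketch of $8(S/n)\log n$ bits. By Theorem \ref{tree}, $8(S/n)\log n>ch^{1/7}$.
\end{proof}

Two questions seem natural. Is there a superlinear bound on total space for a CNF of polynomial size? And do random $3$-CNFs themselves, without composition, need large line space when the coefficients are small? By Proposition \ref{upper}(ii), a proof through sketches would have to use more than expansion.

\end{document}
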